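\documentclass[12pt,reqno]{amsproc}
\usepackage{mathrsfs,amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathscr F}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathscr X}
\newcommand{\Pac}{P_{ac}^{\infty}}
\newcommand{\Cc}{C_c^\infty(\mathbb R^n)}

\begin{document}

\title[Kato-Rosenblum theorem for arbitrary norm ideals]{Perturbations of commuting self-adjoint operators in semifinite von Neumann algebras: the Kato-Rosenblum theorem for arbitrary norm ideals and its converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

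\subjclass[2020]{Primary: 47C15; Secondary: 47A40, 47A55, 47L20}
\keywords{Wave operators, Kato-Rosenblum theorem, norm ideals, commuting tuples, von Neumann algebras}

\begin{abstract}
Let $\M$ be a countably decomposable semifinite von Neumann algebra, and let $\K_\Phi$ be the norm ideal of $\M$ defined by any symmetric function space. We prove that two commuting self-adjoint $n$-tuples affiliated with $\M$ that agree modulo $\K_\Phi$ have unitarily equivalent $\Phi$-absolutely continuous parts. For the Lorentz ideal $\M\cap L^{n,1}$ these are the norm absolutely continuous parts, and the wave operators exist as strong limits and are complete for every $n$. The case $n=1$ is the theorem of Li, Shen, Shi and Wang. The case $n=2$ is new even in $\mathcal B(\mathcal H)$, where it solves a problem of Voiculescu. We also prove the converse: the $\Phi$-absolutely continuous part and the equivalence classes of the spectral projections of open sets classify tuples up to unitary equivalence and arbitrarily small perturbations in $\K_\Phi$. In particular, a self-adjoint operator is diagonal modulo $\M\cap L^1$ if and only if its norm absolutely continuous part vanishes.
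\end{abstract}
\maketitle

\section{Introduction}

This paper takes up the Kato-Rosenblum theorem for semifinite von Neumann algebras of Li, Shen, Shi and Wang \cite{LSSW}. We extend it to commuting tuples and to arbitrary norm ideals, and we prove its converse.

By the classical theorem of Kato \cite{Kato} and Rosenblum \cite{Ros}, wave operators identify the absolutely continuous parts of two self-adjoint operators whose difference is of trace class. Carey and Pincus \cite{CP} obtained the corresponding classification modulo the trace class. For commuting $n$-tuples on a Hilbert space $\mathcal H$, the role of the trace class is played by the Lorentz ideal $\mathcal C_n^-$ of type $(n,1)$; see \cite{V79,V81,BV}. Voiculescu \cite{V81} proved that the wave operators for such perturbations exist as strong limits when $n\ge3$, and Bhutani and Voiculescu \cite{BhV} recently extended this to unbounded tuples. For $n=2$ they obtain only weak limits, which suffice for the invariance of the absolutely continuous part of a bounded pair (see also \cite{Vhyb}). Strong convergence for $n=2$ is posed as an open problem in \cite[Section 7]{Vsur} and is still recorded as open in \cite{BhV}. In another direction, Xia \cite{Xia} proved that the part of a tuple that cannot be diagonalized modulo the trace class is invariant under trace class perturbations.

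Now let $\M$ be a countably decomposable von Neumann algebra with a faithful normal semifinite trace $\tau$. In \cite{LSSW}, a projection $\Pac(H)$, the norm absolutely continuous support, is attached to each self-adjoint operator $H$ affiliated with $\M$. The main theorem there says that, for properly infinite $\M$ and $H'-H\in\M\cap L^1(\M,\tau)$, the strong limits of $e^{itH'}e^{-itH}\Pac(H)$ as $t\to\pm\infty$ exist and have final projection $\Pac(H')$. A stationary proof was given in \cite{LW}. Q.~Li \cite{QLi} has treated commuting tuples of unitaries whose perturbations factor through jointly smooth operators. Building on \cite{V79,LSS}, Ber, Sukochev, Zanin and Zhao characterized diagonality modulo a norm ideal by the vanishing of the quasicentral modulus \cite{BSZZ1}. They also showed that every $n$-tuple is diagonal modulo any symmetric space whose bounded part is not contained in $L^{n,1}$, and they pointed out that the remaining case calls for a suitable absolutely continuous part \cite{BSZZ2}.

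To state our results, let $\K_\Phi\subseteq\M$ be the norm ideal given by a symmetric function space with norm $\Phi$. The space need not be separable, and $\M$ need not be properly infinite. An \emph{$n$-tuple} means $n$ strongly commuting self-adjoint operators affiliated with $\M$, and $E_H$ denotes the joint spectral measure of the $n$-tuple $H$. We call $H'$ a \emph{local $\Phi$-perturbation} of $H$ if
\[
f(H')-f(H)\in\K_\Phi\qquad\text{for all } f\in\Cc .
\]
This holds if the differences $H_j'-H_j$, or only the differences of the resolvents, lie in $\K_\Phi$. Following \cite{V81}, we define the \emph{$\Phi$-absolutely continuous support} $P_\Phi(H)$ by means of quasicentral nets (Definition \ref{def:P}).

\medskip
\noindent{\sc Theorem} \ref{thm:KR}. {\em If $H'$ is a local $\Phi$-perturbation of an $n$-tuple $H$, then there is $W\in\M$ with
\[
W^*W=P_\Phi(H),\qquad WW^*=P_\Phi(H'),\qquad WE_H(\cdot)=E_{H'}(\cdot)W .
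\]
If $\Phi$ is not the trace norm, then $e^{itH'}e^{-itH}P_\Phi(H)$, $t\in\R^n$, converges strongly in the mean to such a $W$.}
\medskip

The full statement also gives true strong convergence along a class of sequences, and this class cannot be enlarged. In Theorem \ref{thm:id} we show that $P_\Phi(H)=\Pac(H)$ for the Lorentz norm $\Phi=\|\cdot\|_{n,1}$. This leads to the next result.

\medskip
\noindent{\sc Theorem} \ref{thm:Lor}. {\em Let $n\ge2$, and let $H'$ be a local $\|\cdot\|_{n,1}$-perturbation of an $n$-tuple $H$. Then
\[
W=sot\text{-}\lim_{|t|\to\infty}e^{itH'}e^{-itH}\Pac(H)
\]
exists, intertwines $H$ and $H'$, and satisfies $W^*W=\Pac(H)$ and $WW^*=\Pac(H')$. Moreover, $u_m(H')^*u_m(H)\Pac(H)\to W$ strongly for all unimodular Borel functions $u_m$ such that $u_m(H)\Pac(H)\to0$ weakly.}
\medskip

For $n=2$ and $\M=\mathcal B(\mathcal H)$ this solves Voiculescu's problem. The space $L^{n,1}$ is optimal by \cite{BSZZ2}, and the projection $\Pac(H)$ is optimal by Corollary \ref{cor:max}. Our last main result shows that no invariant has been missed.

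\medskip
\noindent{\sc Theorem} \ref{thm:class}. {\em For $n$-tuples $H$ and $H'$ the following are equivalent.
\begin{enumerate}
\item[(i)] For every $\epsilon>0$ there are a unitary $U\in\M$ and $K_j\in\K_\Phi$ with $H_j'=UH_jU^*+K_j$ and $\max\{\|K_j\|,\Phi(K_j)\}<\epsilon$ for all $j$.
\item[(ii)] The restrictions of $H$ to $P_\Phi(H)$ and of $H'$ to $P_\Phi(H')$ are unitarily equivalent in $\M$, and $E_H(O)\sim E_{H'}(O)$ for every open $O\subseteq\R^n$.
\end{enumerate}}
\medskip

The same proof shows that an $n$-tuple is diagonal modulo $\M\cap L^{n,1}$ exactly when $\Pac(H)=0$ (Corollary \ref{cor:diag}). For $n=1$ this is the converse of \cite[Proposition 5.3.4]{LSSW}.

The main idea is the following. Suppose that $X$ commutes with $H$ modulo $\K_\Phi$, and that $\Phi$ is not the trace norm. The time averages of $X$ differ from $X$ by operators that are locally in $\K_\Phi$, and their commutators with $H$ tend to zero in the norm $\Phi$. On $P_\Phi(H)$, all nets with these two properties have the same strong limit. Both properties pass to products, so the limit is a $*$-homomorphic function of $X$. Hence the averaged wave operator is isometric and complete.

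Section 2 fixes notation. Section 3 constructs $P_\Phi(H)$ and the homomorphism. Section 4 identifies $P_\Phi(H)$ for the Lorentz norm. Section 5 contains the Kato-Rosenblum theorems, and Section 6 their converse.

\section{Preliminaries and Notation}

Throughout, $\M\subseteq\mathcal B(\mathcal H)$ is a countably decomposable von Neumann algebra with a faithful normal semifinite trace $\tau$. We write $R(X)$ for the range projection of $X$ and put $\F=\{X\in\M:\tau(R(X))<\infty\}$. The weak topology of $\M$ means the $\sigma$-weak topology.

\subsection{Norm ideals}

We refer to \cite{KPS,DDP,DPS} for this subsection. Let $\X$ be a symmetric Banach function space on $(0,\infty)$ that does not contain the constant $1$, and let $\X^\times$ be its K\"othe dual. Let $\mu(X)$ denote the singular value function of a $\tau$-measurable operator $X$. Put
\[
L_\Phi=\{X:\mu(X)\in\X\},\qquad \Phi(X)=\|\mu(X)\|_{\X},\qquad \K_\Phi=\M\cap L_\Phi .
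\]
Then $L_\Phi$ is a Banach $\M$-bimodule. The ideal $\K_\Phi$ is complete for $\Phi_\infty=\max\{\|\cdot\|,\Phi\}$ and lies in the operator norm closure of $\F$.

If $\X\subseteq L^1$, we replace $\X$ by $L^1$ and say that $\Phi$ is the \emph{trace norm}. Otherwise we arrange that $\|\chi_{(0,t)}\|_\X\to0$ as $t\to0$, replacing $\X$ by $\X+L^1$ if necessary. These replacements change neither $\K_\Phi$ nor, up to equivalence, $\Phi_\infty$. After them, the closure of $L^1\cap L^\infty$ in $\X$ is separable. We call $\Phi$ \emph{separable} if $\X$ itself is. The following facts are standard.
\begin{enumerate}
\item[(F1)] The $\Phi$-continuous functionals on $\F$ are the maps $\tau(\,\cdot\,Y)$ with $\mu(Y)\in\X^\times$. Here $Y$ is unique, and $|\tau(XY)|\le\int_0^\infty\mu_t(X)\mu_t(Y)\,dt$. If $\Phi$ is not the trace norm, then $1\notin\X^\times$, so $\mu_t(Y)\to0$ as $t\to\infty$. In that case $Y$ is the sum of an element of $L^1(\M,\tau)$ and an operator of arbitrarily small norm.
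\item[(F2)] Let $(X_\alpha)$ be a bounded net in $\M$. If $X_\alpha\to0$ strongly, then $\Phi(X_\alpha F)\to0$ for $F\in\F$. If $\Phi(X_\alpha)\to0$, then $X_\alpha\to0$ strongly. If the net converges both strongly and in $L_\Phi$, then the limits agree.
\item[(F3)] If $\Phi$ is separable, then $\F$ is dense in $L_\Phi$ and $\Phi_\infty$-dense in $\K_\Phi$. Moreover, a linear map that is contractive for $\|\cdot\|$ and for $\|\cdot\|_1$ is then contractive for $\Phi$.
\end{enumerate}
The Lorentz norm
\[
\|X\|_{n,1}=\int_0^\infty\mu_t(X)\,d(t^{1/n})=\int_0^\infty\tau\big(\chi_{(a,\infty)}(|X|)\big)^{1/n}\,da
\]
is separable, and it is the trace norm only for $n=1$.

\subsection{Commuting tuples}

For an $n$-tuple $H$ and $t\in\R^n$, let $e^{itH}=e^{it_1H_1}\cdots e^{it_nH_n}$. We denote by $\N_H$ the von Neumann algebra of all elements of $\M$ that commute with $E_H$. For a projection $q\in\N_H$, the restriction $Hq$ is regarded as a tuple affiliated with $q\M q$. A tuple is \emph{diagonal} if it equals $\sum_k\lambda_kq_k$, where $\lambda_k\in\R^n$ and the $q_k\in\M$ are projections with sum $I$.

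Lebesgue measure is written $|\Delta|$. A \emph{dyadic cube} is a set $2^{-k}(m+[0,1)^n)$ with $k\ge0$ and $m\in\mathbb Z^n$.

\begin{lemma}\label{lem:res}
If $(H_j'+i)^{-1}-(H_j+i)^{-1}\in\K_\Phi$ for all $j$, then $H'$ is a local $\Phi$-perturbation of $H$. In particular, this is so if $H_j'=H_j+K_j$ with $K_j\in\K_\Phi$.
\end{lemma}

\begin{proof}
The Cayley transforms satisfy $U_j'-U_j\in\K_\Phi$, so $\Phi_\infty(U'^k-U^k)=O(|k|)$ for $k\in\mathbb Z^n$. Under the Cayley transform, $f\in\Cc$ becomes a smooth function on the torus. Hence $f(H')-f(H)=\sum_kc_k(U'^k-U^k)$ with rapidly decreasing $c_k$. The last assertion follows from the resolvent identity.
\end{proof}

\section{The $\Phi$-Absolutely Continuous Support}

In this section $H$ is a fixed $n$-tuple, $E=E_H$ and $\N=\N_H$. Consider the $*$-algebra
\[
\mathcal E=\{X\in\M:[f(H),X]\in\K_\Phi\text{ for all }f\in\Cc\}.
\]

\subsection{Definition and approximate units}

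A net $(X_\alpha)$ in $\mathcal E$ is \emph{$\Phi$-central} if it is bounded in operator norm and $\Phi([f(H),X_\alpha])\to0$ for all $f\in\Cc$. Sums, products and adjoints of such nets are $\Phi$-central. By (F2), their weak cluster points lie in $\N$. So the set $\mathcal I$ of weak limits of $\Phi$-central nets in $\F$ is a self-adjoint two-sided ideal of $\N$.

\begin{definition}\label{def:P}
The $\Phi$-absolutely continuous support $P=P_\Phi(H)$ is the central projection of $\N$ for which $\N(I-P)$ is the weak closure of $\mathcal I$.
\end{definition}

Every projection of finite trace in $\N$ belongs to $\mathcal I$ and is therefore orthogonal to $P$. For a projection $q\in\N$, the ideal associated with $Hq$ is $q\mathcal Iq$. Hence
\begin{equation}\label{eq:corner}
P_\Phi(Hq)=qP_\Phi(H).
\end{equation}
The next two lemmas adapt ideas of Voiculescu \cite{V81,V90}.

\begin{lemma}\label{lem:unit}
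There is a $\Phi$-central net of positive contractions in $\F$ that converges strongly to $I-P$.
\end{lemma}

\begin{proof}
Convex combinations of tails turn a weakly convergent $\Phi$-central net into a $*$-strongly convergent one. So it suffices to show that $I-P$ lies in the set $\mathcal S$ of weak limits of $\Phi$-central nets of positive contractions in $\F$. This set is weakly closed.

Let $Z\in\mathcal I$ be the $*$-strong limit of a $\Phi$-central net $(Z_\alpha)$ in $\F$, and choose $c>0$ with $c\|Z_\alpha\|^2\le1$. The net $I-(I-cZ_\alpha^*Z_\alpha)^m$ shows that $I-(I-cZ^*Z)^m\in\mathcal S$. Letting $m\to\infty$, we get $R(Z^*)\in\mathcal S$. These projections are upward directed, as one sees from $Z_1^*Z_1+Z_2^*Z_2$, and their supremum is $I-P$.
\end{proof}

Suppose that $\Phi$ is not the trace norm, and let $w\in\X^\times$ be nonzero, nonnegative and decreasing. The functions $g$ with $\mu_t(g)\to0$ as $t\to\infty$ and $\int\mu(g)w<\infty$ form a separable symmetric space containing $\X$. Let $\Phi_w(X)=\int\mu(X)w$ be its norm. It is not the trace norm, and $\K_\Phi\subseteq\K_{\Phi_w}$.

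\begin{lemma}\label{lem:sep}
If $\Phi$ is not the trace norm, then $P_\Phi(H)=\bigvee_wP_{\Phi_w}(H)$.
\end{lemma}

\begin{proof}
Since $\Phi_w\le\|w\|_{\X^\times}\Phi$, we have $P_{\Phi_w}(H)\le P_\Phi(H)$. It remains to show that $q=I-\bigvee_wP_{\Phi_w}(H)$ lies in $\mathcal I$.

Suppose it does not. Then there are $f_1,\dots,f_k\in\Cc$ and a convex weak neighbourhood $\mathcal U$ of $q$ such that $\sum_i\Phi([f_i(H),A])$ is bounded away from zero on the convex set $\mathcal C$ of positive contractions $A\in\F\cap\mathcal U$. By the Hahn-Banach theorem and (F1), there are $Y_i$ with $\mu(Y_i)\in\X^\times$ and
\[
\operatorname{Re}\sum_i\tau([f_i(H),A]Y_i)\ge1,\qquad A\in\mathcal C .
\]
For $w=\sum_i\mu(Y_i)$ it follows that $\sum_i\Phi_w([f_i(H),A])\ge1$ on $\mathcal C$. Let $(A_\alpha)$ be the net of Lemma \ref{lem:unit} for $\Phi_w$. Then $(qA_\alpha q)$ is $\Phi_w$-central and converges to $q$, so it is eventually in $\mathcal C$. This is a contradiction.
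\end{proof}

\subsection{A homomorphism onto $\N P$}

\emph{For the rest of Section 3, $\Phi$ is separable.} Let $\mathcal L$ be the set of $Z\in\mathcal E$ such that $E(\Omega)ZE(\Omega)\in\K_\Phi$ for all bounded Borel sets $\Omega$. If $g\in\Cc$ equals $1$ on $\Omega$, then for $Z\in\mathcal L$
\[
ZE(\Omega)=g(H)ZE(\Omega)-[g(H),Z]E(\Omega)\in\K_\Phi .
\]
It follows that $\mathcal L$ is a self-adjoint two-sided ideal of $\mathcal E$.

\begin{lemma}\label{lem:key}
If $(Z_\alpha)$ is a $\Phi$-central net in $\mathcal L$, then $Z_\alpha P\to0$ strongly.
\end{lemma}

\begin{proof}
Let $e=E(\Omega)$ with $\Omega$ bounded. The net $(eZ_\alpha^*Z_\alpha e)$ is $\Phi$-central and lies in $\K_\Phi$. By (F3), all its weak cluster points belong to $\mathcal I$. Hence $PeZ_\alpha^*Z_\alpha eP\to0$ weakly, that is, $Z_\alpha Pe\to0$ strongly. The ranges of the projections $e$ have dense union.
\end{proof}

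Let $\mathcal E_0$ be the set of $X\in\mathcal E$ for which there is a $\Phi$-central net $(X_\alpha)$ with $X_\alpha-X\in\mathcal L$ for all $\alpha$. We say that such a net \emph{represents} $X$.

\begin{proposition}\label{prop:hom}
For $X\in\mathcal E_0$, the strong limit $\Gamma(X)=\lim_\alpha X_\alpha P$ exists and does not depend on the representing net. The set $\mathcal E_0$ is a $*$-algebra containing $\N$ and $\mathcal L$, and $\Gamma:\mathcal E_0\to\N P$ is a $*$-homomorphism. It vanishes on $\mathcal L$, and $\Gamma(X)=XP$ for $X\in\N$.
\end{proposition}

\begin{proof}
If $(X_\alpha)$ and $(X'_\beta)$ represent $X$, then $(X_\alpha-X'_\beta)$ is a $\Phi$-central net in $\mathcal L$, indexed by the product of the two directed sets. Lemma \ref{lem:key} now gives both the existence and the uniqueness of the limit. Since $(X_\alpha P)$ is $\Phi$-central, the limit lies in $\N P$.

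Let $(Y_\beta)$ represent $Y$. As $\mathcal L$ is a self-adjoint ideal, the nets $(X_\alpha+Y_\beta)$, $(X_\alpha Y_\beta)$ and $(X_\alpha^*)$ represent $X+Y$, $XY$ and $X^*$. We have
\[
X_\alpha Y_\beta P=X_\alpha\big(Y_\beta P-\Gamma(Y)\big)+X_\alpha P\,\Gamma(Y)\longrightarrow\Gamma(X)\Gamma(Y).
\]
Weak limits in $(PX_\alpha P)^*=PX_\alpha^*P$ give $\Gamma(X)^*=\Gamma(X^*)$. The remaining assertions follow by using constant nets.
\end{proof}

\subsection{Time averages}

Put $\sigma_t(X)=e^{itH}Xe^{-itH}$ and
\[
M_r(X)=(2r)^{-n}\int_{[-r,r]^n}\sigma_t(X)\,dt,\qquad r>0,
\]
the integral being weak. By (F3), $M_r$ is a $\Phi$-contraction of $\K_\Phi$.

For real $f\in\Cc$, let $z_f=P_\Phi(f(H))$ be the support associated with the single operator $f(H)$. It is central in $\N_{f(H)}$, which contains $\N$ and the range of $E$. So $z_f$ is a central projection of $\N$.

\begin{proposition}\label{prop:av}
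Let $X\in\mathcal E$. Assume either that
\begin{enumerate}
\item[(a)] $\Phi$ is not the trace norm, or that
\item[(b)] $\Phi$ is the trace norm and $Xz_f=0$ for every real $f\in\Cc$.
\end{enumerate}
Then the net $(M_r(X))_{r\to\infty}$ represents $X$. In particular, $X\in\mathcal E_0$.
\end{proposition}

\begin{proof}
Since $[f(H),M_r(X)]=M_r([f(H),X])$, we have $M_r(X)\in\mathcal E$. Let $e=E(\Omega)$ with $\Omega$ bounded, and let $\delta_j=i[H_je,\,\cdot\,]$. If $f_j\in\Cc$ is the $j$-th coordinate function on $\Omega$, then $\delta_j(eXe)=ie[f_j(H),X]e\in\K_\Phi$. Therefore
\[
e(\sigma_t(X)-X)e=\sum_{k\ge1}\frac{(t_1\delta_1+\dots+t_n\delta_n)^k}{k!}(eXe)
\]
is a continuous function of $t$ with values in $(\K_\Phi,\Phi_\infty)$. Hence $M_r(X)-X\in\mathcal L$.

Fix a real $f\in\Cc$ and put $K=[f(H),X]$. We must show that $\Phi(M_r(K))\to0$. For $F\in\F$ and $s\in\R^n$, the operators $M_r(\sigma_s(F)-F)$ tend to zero in $\|\cdot\|$ and in $\|\cdot\|_1$, hence in $\Phi$. So it suffices to show that $K$ lies in the closed span in $L_\Phi$ of the elements $\sigma_s(F)-F$. By the Hahn-Banach theorem, (F1) and (F3), this amounts to proving that $\tau(KY)=0$ whenever $\mu(Y)\in\X^\times$ and $\sigma_s(Y)=Y$ for all $s$.

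In case (a), $\mu_t(Y)\to0$, so $Y_m=Y\chi_{(1/m,m)}(|Y|)$ belongs to $\F\cap\N$. As $KY\in L^1(\M,\tau)$, we get
\[
\tau(KY)=\lim_m\tau(KY_m)=\lim_m\tau([f(H),XY_m])=0 .
\]

In case (b), $Y\in\N$ and $KYz_f=0$. Lemma \ref{lem:unit}, applied to the bounded operator $f(H)$, gives contractions $A_\alpha\in\F$ with $A_\alpha\to I-z_f$ strongly and $\|[f(H),A_\alpha]\|_1\to0$. Thus
\[
\tau(KY)=\lim_\alpha\tau([f(H),XY]A_\alpha)=\lim_\alpha\tau(XY[A_\alpha,f(H)])=0 .\qedhere
\]
\end{proof}

The next proposition passes from averages to individual times.

\begin{proposition}\label{prop:strong}
Suppose that $\Phi$ is not the trace norm. Let $(U_m)$ be a bounded sequence in $\N$ such that $FU_mP\to0$ strongly for every $F\in\F$. Then, for every $X\in\mathcal E$,
\[
(X-\Gamma(X))U_mP\to0\quad\text{strongly}.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{prop:av}, $\mathcal E_0=\mathcal E$. Put
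\[
Z=P(X-\Gamma(X))^*(X-\Gamma(X))P,\qquad Z_m=U_m^*ZU_m .
\]
Since $\Gamma$ is a homomorphism, $\Gamma(Z_m)=0$. If the assertion fails, then after passing to a subsequence there are $x=Px$ and $\epsilon>0$ with $\langle Z_mx,x\rangle\ge\epsilon$ for all $m$.

Let $f\in\Cc$ and $K=[f(H),Z]=KP$. We claim that $[f(H),Z_m]=U_m^*KU_m$ tends to zero in the weak topology of the Banach space $L_\Phi$. By density it is enough to show that $\tau(U_m^*FU_mPY)\to0$ for $F\in\F$ and $Y$ as in (F1). Write $Y=Y_1+Y_2$ with $Y_1\in L^1(\M,\tau)$ and $\|Y_2\|$ small. The contribution of $Y_1$ tends to zero, because $U_m^*FU_mP\to0$ strongly. That of $Y_2$ is at most $\|U_m\|^2\|F\|_1\|Y_2\|$. This proves the claim.

Mazur's theorem, applied to finitely many $f$ at a time, now gives a $\Phi$-central net $(S_\alpha)$ of convex combinations of the $Z_m$. We have $\langle S_\alpha x,x\rangle\ge\epsilon$ and $\Gamma(S_\alpha)=0$. By Proposition \ref{prop:av}, we can choose $r_\alpha$ with $\langle M_{r_\alpha}(S_\alpha)x,x\rangle<\epsilon/2$. The net $(S_\alpha-M_{r_\alpha}(S_\alpha))$ lies in $\mathcal L$, and it is $\Phi$-central because each $M_r$ is a $\Phi$-contraction. It does not tend to zero on $x$, which contradicts Lemma \ref{lem:key}.
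\end{proof}

\section{The Norm Absolutely Continuous Support of a Tuple}

We keep the notation $H$, $E$, $\N$ and $\sigma_t$ of Section 3.

\subsection{Lipschitz operators}

\begin{definition}
An operator $A\in\M$ is $H$-Lipschitz, with constant $c$, if $\|A^*E(\Delta)A\|\le c|\Delta|$ for all Borel sets $\Delta\subseteq\R^n$. The norm absolutely continuous support $\Pac(H)$ is the supremum of the projections $R(A)$ over all $H$-Lipschitz $A$.
\end{definition}

This condition is Kato's smoothness condition for $A^*$; compare \cite{LW,QLi}. If $A$ is $H$-Lipschitz, so is $TAX$ for $T\in\N$ and $X\in\M$. Hence $\Pac(H)$ is a central projection of $\N$. Also, it suffices in the definition to use those $A\in\F$ with $A=E(\Omega)A$ for some bounded $\Omega$. We call such $H$-Lipschitz operators \emph{elementary}. Clearly $E(\Delta)\Pac(H)=0$ if $|\Delta|=0$. For $\M=\mathcal B(\mathcal H)$, rank one operators show that $\Pac(H)$ is the usual absolutely continuous projection.

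\begin{remark}\label{rem:same}\rm
For $n=1$, the support is defined in \cite{LSSW} as the supremum of the projections $p$ for which $\lambda\mapsto pE((-\infty,\lambda])p$ is locally absolutely continuous in norm. The two definitions agree. If $A$ is $H$-Lipschitz, so are the projections $\chi_{(\epsilon,\infty)}(AA^*)\in A\M$, which increase to $R(A)$. Conversely, let $p$ be as above, and let $\psi$ be the derivative of the variation function of that map. Then $\|pE(\Delta)p\|\le\int_\Delta\psi$. So the operators $E(\{\psi\le m\})p$ are $H$-Lipschitz, and they converge strongly to $p$.
\end{remark}

\begin{lemma}\label{lem:smooth}
Let $A$ be elementary with constant $c$, and let $F\in\F$.
\begin{enumerate}
\item[(i)] $\int_{\R^n}\|A^*e^{itH}F\|_2^2\,dt\le(2\pi)^nc\|F\|_2^2$.
\item[(ii)] Let $u_m$ be uniformly bounded Borel functions with $u_m(H)\Pac(H)\to0$ weakly. Then $\|Fu_m(H)A\|_2\to0$, and $Fu_m(H)\Pac(H)\to0$ strongly.
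\end{enumerate}
Part {\rm(ii)} applies to $u_m(H)=e^{-it_mH}$ whenever $|t_m|\to\infty$.
\end{lemma}

\begin{proof}
Consider the $L^2(\M,\tau)$-valued measure $\nu(\Delta)=A^*E(\Delta)F$. Write $\|E(\Delta)\Pac(H)F\|_2^2=\int_\Delta\rho$. Then $\|\nu(\Delta)\|_2^2\le c|\Delta|\int_\Delta\rho$. As $\nu$ is carried by a bounded set, it has finite variation. So it has a Bochner integrable density $h$, and Lebesgue differentiation gives $\|h\|_2^2\le c\rho$ almost everywhere. For bounded Borel $u$ we have $A^*u(H)F=\int uh$. Thus (i) follows from Plancherel's theorem.

In (ii), the hypothesis gives $\int\bar u_mg\rho\to0$ for every bounded Borel function $g$. Since $h$ vanishes where $\rho$ does, it is an $L^1$-limit of finite sums $\sum_ig_i\rho\,\xi_i$ with $\xi_i\in L^2(\M,\tau)$. Hence $\|A^*u_m(H)^*F\|_2\to0$. Replacing $F$ by $F^*$ and taking adjoints gives the first claim. It implies that $Fu_m(H)A\to0$ strongly, and the ranges of the elementary operators span a dense subspace of $\Pac(H)\mathcal H$. The last assertion is the Riemann-Lebesgue lemma.
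\end{proof}

\subsection{The Lorentz norm}

For $\M=\mathcal B(\mathcal H)$ the following theorem is due to Voiculescu \cite{V79}.

\begin{theorem}\label{thm:id}
Let $n\ge1$ and $\Phi=\|\cdot\|_{n,1}$. Then $P_\Phi(H)=\Pac(H)$ for every $n$-tuple $H$.
\end{theorem}

\begin{proof}
\emph{Step 1: $\Pac(H)\le P_\Phi(H)$.} Let $A=E(\Omega)A$ be elementary with constant $c$, and let $f_j\in\Cc$ be the $j$-th coordinate function on $\Omega$. For $K\in\F$ put $g_K(t)=\tau(A^*\sigma_t(K)A)$. This function is smooth, and it vanishes at infinity by Lemma \ref{lem:smooth}(ii).

Let $v$ be a partial isometry with $\tau(v^*v)=s^n<\infty$. Then
\[
|g_v(t)|\le\|A\|_2^2\quad\text{and}\quad|g_v(t)|\le\|A^*e^{itH}v\|_2\,\|A^*e^{itH}v^*v\|_2 .
\]
By Lemma \ref{lem:smooth}(i), the second bound gives $\int|g_v|\le(2\pi)^ncs^n$. Splitting the integral at $|t|=s$, we find $\int|g_v(t)|\,|t|^{1-n}dt\le c's$, where $c'$ depends only on $A$ and $n$. If $K=v|K|$ is a polar decomposition, then $K=\int_0^\infty v\chi_{(a,\infty)}(|K|)\,da$. Consequently
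\[
\int_{\R^n}|g_K(t)|\,|t|^{1-n}dt\le c'\|K\|_{n,1},\qquad K\in\F .
\]
For $Z\in\F$ we have $\partial_jg_Z=ig_{[f_j(H),Z]}$. Integrating along the rays from the origin and averaging over directions, we obtain
\[
|\tau(A^*ZA)|=|g_Z(0)|\le c''\sum_j\|[f_j(H),Z]\|_{n,1}.
\]
So the normal functional $\tau(A^*\cdot A)$ vanishes on $\mathcal I$, and hence at $I-P_\Phi(H)$. Thus $R(A)\le P_\Phi(H)$.

\emph{Step 2: $P_\Phi(H)\le\Pac(H)$.} It suffices to prove that $P_\Phi(H)p=0$ for each projection $p\le I-\Pac(H)$ of finite trace. Fix $N\ge1$ and define
\[
Q_k=\sum_C\chi_{(N|C|,\infty)}\big(E(C)pE(C)\big),
\]
where $C$ runs over the dyadic cubes of side $2^{-k}$. The projection $Q_k$ commutes with each of these $E(C)$. We have
\begin{equation}\label{eq:Q}
\tau(Q_k)\le 2^{kn}\tau(p)/N,\qquad \|pE(C)(I-Q_k)p\|\le N|C| .
\end{equation}
The first bound is Chebyshev's inequality. The second holds because its left side equals $\|(I-Q_k)E(C)pE(C)(I-Q_k)\|$. By additivity, the second bound also holds for larger dyadic cubes.

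Let $T\ge0$ be a weak cluster point of $(I-Q_k)_k$. It commutes with $E(C)$ for all dyadic $C$, so $T\in\N$. The inequality $\|pTE(\Delta)p\|\le N|\Delta|$ holds for dyadic cubes, hence for open sets, and hence for Borel sets. So $T^{1/2}p$ is $H$-Lipschitz, and
\[
T^{1/2}p=\Pac(H)T^{1/2}p=T^{1/2}\Pac(H)p=0 .
\]
It follows that $\|(I-Q_k)p\|_2^2=\tau(p(I-Q_k)p)\to0$.

Choose $k$ with $\|(I-Q_k)p\|_2<1/N$, and put $Z_N=Q_k$. A function $f\in\Cc$ is within $c_f2^{-k}$ of a function that is constant on each dyadic cube of side $2^{-k}$. So $[f(H),Z_N]$ has norm at most $2c_f2^{-k}$, and its range projection has trace at most $2\tau(Q_k)$. By \eqref{eq:Q},
\[
\|[f(H),Z_N]\|_{n,1}\le2c_f\big(2\tau(p)/N\big)^{1/n}.
\]
Thus $(Z_N)$ is a $\Phi$-central sequence in $\F$. Any weak cluster point $Z$ of it lies in $\mathcal I$ and satisfies $Zp=p$. Therefore $P_\Phi(H)p=0$.
\end{proof}

\section{Existence and Completeness of Wave Operators}

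In this section $\Phi$ is again arbitrary.

\subsection{One self-adjoint operator}

We use the following result \cite[Theorem 5.1.1]{LSSW}, together with Remark \ref{rem:same}. \emph{Let $H,H'$ be self-adjoint and affiliated with $\M$. Suppose that $J\in\M$ maps $\mathcal D(H)$ into $\mathcal D(H')$ and that $H'J-JH$ extends to an element of $\M\cap L^1(\M,\tau)$. Then $e^{itH'}Je^{-itH}\Pac(H)$ converges strongly as $t\to\pm\infty$.} The assumption in \cite{LSSW} that $\M$ is properly infinite is removed by extending the operators by zero to $\M\bar\otimes\mathcal B(\ell^2)$. This result is needed only for the trace norm. The usual localization argument gives the following form of the main theorem of \cite{LSSW}.

\begin{proposition}\label{prop:one}
Let $n=1$, and let $H'$ be a local $\|\cdot\|_1$-perturbation of $H$. Then the strong limits $W_\pm$ of $e^{itH'}e^{-itH}\Pac(H)$ as $t\to\pm\infty$ exist. They intertwine $E_H$ and $E_{H'}$, and $W_\pm^*W_\pm=\Pac(H)$, $W_\pm W_\pm^*=\Pac(H')$.
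\end{proposition}

\begin{proof}
For $f\in C_c^\infty(\R)$ put $g(\lambda)=\lambda f(\lambda)$ and $J=f(H')f(H)$. Then $H'J-JH$ extends to $g(H')f(H)-f(H')g(H)$. Both this operator and $J-f(H)^2$ lie in $\M\cap L^1$. By the quoted result and Lemma \ref{lem:smooth}(ii), $e^{itH'}e^{-itH}\Pac(H)f(H)^2$ converges strongly. So $W_\pm$ exist.

They are isometric on $\Pac(H)\mathcal H$, and they intertwine the unitary groups, hence the spectral measures. It follows that $W_\pm A$ is $H'$-Lipschitz if $A$ is $H$-Lipschitz, so $R(W_\pm)\le\Pac(H')$. The same holds for the limits $W_\pm'$ obtained by exchanging $H$ and $H'$. Multiplying the strong limits then gives $W_\pm W'_\pm=\Pac(H')$.
\end{proof}

\subsection{Kato-Rosenblum theorem for arbitrary norm ideals}

\begin{theorem}\label{thm:KR}
Let $H'$ be a local $\Phi$-perturbation of an $n$-tuple $H$, and put $P=P_\Phi(H)$. Then there is $W\in\M$ such that
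\begin{equation}\label{eq:W}
W^*W=P,\qquad WW^*=P_\Phi(H'),\qquad WE_H(\cdot)=E_{H'}(\cdot)W .
\end{equation}
If $\Phi$ is not the trace norm, then $W$ can be chosen with the following further properties.
\begin{enumerate}
\item[(i)] For every $x\in\mathcal H$,
\[
\lim_{r\to\infty}(2r)^{-n}\int_{[-r,r]^n}\|e^{itH'}e^{-itH}Px-Wx\|^2\,dt=0 .
\]
\item[(ii)] If $u_m$ are unimodular Borel functions such that $Fu_m(H)P\to0$ strongly for all $F\in\F$, then $u_m(H')^*u_m(H)P\to W$ strongly.
\end{enumerate}
\end{theorem}

\begin{proof}
We apply Section 3 to $\tilde H=H\oplus H'$ in $M_2(\M)$, with matrix units $e_{ij}$. The symbols $\N$, $\mathcal E$, $\Gamma$ and $z_f$ now refer to $\tilde H$. By \eqref{eq:corner}, $\tilde P=P_\Phi(\tilde H)=P\oplus P_\Phi(H')$. The hypothesis says that $e_{21}\in\mathcal E$. Condition \eqref{eq:W} says that $W\otimes e_{21}$ implements an equivalence $e_{11}\tilde P\sim e_{22}\tilde P$ in $\N$.

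\emph{Case 1: $\Phi$ is separable and is not the trace norm.} By Propositions \ref{prop:hom} and \ref{prop:av}, $\Gamma$ is a $*$-homomorphism on $\mathcal E$, and $\Gamma(e_{ii})=e_{ii}\tilde P$. Hence $\Gamma(e_{21})=W\otimes e_{21}$, where $W$ satisfies \eqref{eq:W}.

Let $W_r$ be the average of $e^{itH'}e^{-itH}$ over $[-r,r]^n$. Then $M_r(e_{21})=W_r\otimes e_{21}$, so $W_rP\to W$ strongly. The average in (i) equals $2\|Wx\|^2-2\operatorname{Re}\langle W_rPx,Wx\rangle$, which tends to zero.

For (ii), apply Proposition \ref{prop:strong} with $X=e_{21}$ and $U_m=u_m(H)\oplus0$. It gives $(I-W)u_m(H)P\to0$ strongly, and by \eqref{eq:W}
\begin{equation}\label{eq:diff}
u_m(H')^*u_m(H)P-W=u_m(H')^*(I-W)u_m(H)P .
\end{equation}

\emph{Case 2: $\Phi$ is not separable.} Case 1 applies to each norm $\Phi_w$ of Lemma \ref{lem:sep} and gives an operator $W_w$. The vectors $x$ for which $e^{itH'}e^{-itH}x$ has a limit in the mean, in the sense of (i), form a closed subspace. The limit is a linear isometric function of $x$. By Lemma \ref{lem:sep}, this subspace contains $P\mathcal H$. We obtain a partial isometry $W\in\M$ with initial projection $P$ that satisfies (i) and $WP_{\Phi_w}(H)=W_w$. Its final projection is $\bigvee_wP_{\Phi_w}(H')=P_\Phi(H')$. The intertwining relation and (ii) hold on each $P_{\Phi_w}(H)\mathcal H$, and hence on $P\mathcal H$.

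\emph{Case 3: $\Phi$ is the trace norm.} In $\mathcal B(\mathcal H)$ this case is Xia's theorem \cite{Xia}, and we claim no novelty for the idea of reducing to one variable. Let $f\in\Cc$ be real. By Theorem \ref{thm:id} with $n=1$,
\[
z_f=\Pac(f(H))\oplus\Pac(f(H')).
\]
Let $W_f$ be the wave operator $W_+$ of the pair $f(H),f(H')$, given by Lemma \ref{lem:res} and Proposition \ref{prop:one}. For $g\in\Cc$, Lemma \ref{lem:smooth}(ii) gives
\[
g(H')W_f-W_fg(H)=\lim_{t\to\infty}e^{itf(H')}\big(g(H')-g(H)\big)e^{-itf(H)}\Pac(f(H))=0 .
\]
So $e_{11}z_f\sim e_{22}z_f$ in $\N$. The projection $z=\bigvee_fz_f$ is an orthogonal sum of central projections of $\N$, each below some $z_f$. Therefore $e_{11}z\tilde P\sim e_{22}z\tilde P$.

Put $q=I-z$. By Proposition \ref{prop:av}(b), $X=e_{21}q$ lies in $\mathcal E_0$. Then $\Gamma(X)^*\Gamma(X)=e_{11}q\tilde P$ and $\Gamma(X)=e_{22}\Gamma(X)$. As $q\tilde P$ is central, $e_{11}q\tilde P\precsim e_{22}q\tilde P$ in $\N$. The reverse relation follows by symmetry, so these projections are equivalent. Adding the two equivalences proves \eqref{eq:W}.
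\end{proof}

\begin{remark}\rm
The condition on $(u_m)$ in (ii) is necessary for the conclusion to hold for all $H'$. Indeed, let $p$ be a projection of finite trace, $V=I-2p$ and $H'=VHV$. Then $V\otimes e_{21}$ commutes with $\tilde H$ and differs from $e_{21}$ by an element of $\mathcal L$. So $W=VP$, and the right side of \eqref{eq:diff} is $2u_m(H')^*pu_m(H)P$. For $\M=\mathcal B(\mathcal H)$, the condition says simply that $u_m(H)P\to0$ weakly. For commuting tuples, (ii) thus extends the conclusion of \cite[Theorem 1.5]{V81} from the ideals $\mathcal C_p^-$ with $p>2$ to every $\Phi$ other than the trace norm.
\end{remark}

\subsection{Kato-Rosenblum theorem for the Lorentz ideal}

\begin{theorem}\label{thm:Lor}
Let $n\ge2$, and let $H'$ be a local $\|\cdot\|_{n,1}$-perturbation of an $n$-tuple $H$. Then
\[
W=sot\text{-}\lim_{|t|\to\infty}e^{itH'}e^{-itH}\Pac(H)
\]
exists in $\M$, and it has the following properties.
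\begin{enumerate}
\item[(i)] $W^*W=\Pac(H)$ and $WW^*=\Pac(H')$.
\item[(ii)] $WH_jW^*=H_j'\Pac(H')$ for $1\le j\le n$.
\item[(iii)] $u_m(H')^*u_m(H)\Pac(H)\to W$ strongly for all unimodular Borel functions $u_m$ such that $u_m(H)\Pac(H)\to0$ weakly.
\end{enumerate}
\end{theorem}

\begin{proof}
For $n\ge2$, the norm $\|\cdot\|_{n,1}$ is not the trace norm. Let $W$ be given by Theorem \ref{thm:KR}. Then (i) and (ii) follow from \eqref{eq:W} and Theorem \ref{thm:id}. Part (iii) follows from Theorem \ref{thm:KR}(ii) and Lemma \ref{lem:smooth}(ii). Taking $u_m(H)=e^{-it_mH}$ for an arbitrary sequence with $|t_m|\to\infty$ gives the formula for $W$.
\end{proof}

\section{Classification up to Small Perturbations}

We regard $\M$ as a corner of $\M_\infty=\M\bar\otimes\mathcal B(\ell^2)$. In the proofs below, tuples are affiliated with arbitrary corners $e\M_\infty e$, so that countable direct sums can be formed, and ``central'' refers to $\M_\infty$. We recall three facts of comparison theory for this countably decomposable semifinite algebra; see \cite[Chapters 6 and 8]{KR}.
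\begin{enumerate}
\item[(C1)] A properly infinite projection is equivalent to its central support.
\item[(C2)] If $p$ is finite, there are central projections $z_i$ with sum $I$ and $\tau(pz_i)<\infty$.
\item[(C3)] $p\sim q$ if and only if $\tau(zp)=\tau(zq)$ for all central projections $z$.
\end{enumerate}

For tuples $H$ on $e$ and $H'$ on $e'$, we write $H\approx H'$ if the following holds. For each $\epsilon>0$ there is $U$ with $U^*U=e$, $UU^*=e'$ and $H_j'=UH_jU^*+K_j$, where $\Phi_\infty(K_j)<\epsilon$. This equivalence relation respects countable direct sums.

For a dyadic cube $C$, let $C^+$ be the concentric open cube of three times the side. Let $\zeta_C(H)$ be the smallest central projection $\zeta$ for which $E_H(C^+)(I-\zeta)$ is finite. If $C'\subseteq C$, then $C'^+\subseteq C^+$, so $\zeta_{C'}(H)\le\zeta_C(H)$.

\subsection{Absorption}

The scheme of this subsection is that of Voiculescu's absorption theorem; see \cite{Arv,V79,LSS}.

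\begin{lemma}\label{lem:part}
Let $T$ be a bounded tuple on $e$ with $P_\Phi(T)=0$, and let $\epsilon>0$. There are positive $B_k\in\F$ with $\sum_kB_k^2=e$ and $\sum_{j,k}\Phi([T_j,B_k])<\epsilon$.
\end{lemma}

\begin{proof}
Let $A_\alpha\to e$ be the net of Lemma \ref{lem:unit}, and let $p\le e$ be a projection of finite trace. By (F2), the difference between $A_\alpha$ and $p+(e-p)A_\alpha(e-p)$ tends to zero in $\Phi$. So we can choose recursively positive contractions $A_k\in\F$ with $A_0=0$, $A_kA_{k-1}=A_{k-1}$ and $A_k\uparrow e$, and with $\sum_{j,k}\Phi([T_j,A_k])$ as small as we wish. Put $B_k=\sin(\frac\pi2A_k)\cos(\frac\pi2A_{k-1})$. Then $B_k^2=\sin^2(\frac\pi2A_k)-\sin^2(\frac\pi2A_{k-1})$. The power series show that $\Phi([T_j,B_k])$ is at most an absolute constant times $\Phi([T_j,A_k])+\Phi([T_j,A_{k-1}])$.
\end{proof}

\begin{lemma}\label{lem:band}
Let $H,T$ be tuples. For each dyadic cube $C$ of side $\eta$, let $v_C=E_H(C^+)v_CE_T(C)$ be a contraction. Then $v=\sum_Cv_C$ maps $\mathcal D(T_j)$ into $\mathcal D(H_j)$, and $\|H_jv-vT_j\|\le\kappa\eta$, where $\kappa=2\cdot3^n$.
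\end{lemma}

\begin{proof}
Subtracting the centre of $C$ gives $\|H_jv_C-v_CT_j\|\le2\eta$. The cubes fall into $3^n$ classes, in each of which the $C^+$ are disjoint. Within a class the summands have orthogonal supports and orthogonal ranges. This proves the estimate on the span of the ranges of the $E_T(C)$, which is a core for $T_j$.
\end{proof}

\begin{proposition}\label{prop:abs}
If $P_\Phi(S)=0$ and $E_S(C)\le\zeta_C(H)$ for all dyadic cubes $C$, then $H\oplus S\approx H$.
\end{proposition}

\begin{proof}
By \eqref{eq:corner}, $T=S\oplus S\oplus\cdots$ satisfies the same hypotheses as $S$. Fix $\delta=2^{-l}$. Apply Lemma \ref{lem:part} to $TE_T(D)$ for each dyadic cube $D$ of side $\delta$, and enumerate all the resulting operators. We get positive $B_m\in\F$ and cubes $D_m$ of side $\delta$ with
\[
B_m=E_T(D_m)B_m,\qquad\sum_mB_m^2=E_T(\R^n),\qquad\sum_{j,m}\Phi([T_j,B_m])<\delta .
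\]
Choose powers of two $\eta_m\le\delta$ with $\sum_m\eta_m\Phi(B_m)\le\delta$. For each dyadic $C\subseteq D_m$ of side $\eta_m$, the projection $q_{m,C}=R(E_T(C)B_m)$ has finite trace and lies below $\zeta_C(H)$.

We choose recursively partial isometries $v_{m,C}$ with initial projections $q_{m,C}$ and with mutually orthogonal final projections, that of $v_{m,C}$ lying below $E_H(C^+)$. To see that this is possible, let $r$ be the sum of the finitely many final projections already chosen, and let $p=E_H(C^+)\wedge(I-r)$. Then $E_H(C^+)-p\precsim r$ is finite. So $pz$ is infinite for each nonzero central $z\le\zeta_C(H)$, and (C1) gives $q_{m,C}\precsim p$.

Put $V_m=\sum_Cv_{m,C}$. These partial isometries have orthogonal ranges, and $V_m^*V_mB_m=B_m$. Hence $V=\sum_mV_mB_m$ converges strongly to an isometry from the space of $T$ into that of $H$. For $D$ of side $\delta$ we have $VE_T(D)=E_H(D^+)VE_T(D)$. By Lemma \ref{lem:band}, $L_j=H_jV-VT_j$ extends to an operator of norm at most $\kappa\delta$. Moreover,
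\[
L_jE_T(D)=\sum_{m:\,D_m=D}\Big((H_jV_m-V_mT_j)B_m+V_m[T_j,B_m]\Big)
\]
strongly. By Lemma \ref{lem:band} again, $\|H_jV_m-V_mT_j\|\le\kappa\eta_m$. Summing over $m$ and $D$ and using (F2), we obtain $\Phi_\infty(L_j)\le(\kappa+1)\delta$. Taking adjoints shows that $V^*$ maps $\mathcal D(H_j)$ into $\mathcal D(T_j)$, with $T_jV^*-V^*H_j=-L_j^*$ there.

Let $\theta$ be the shift on the summands of $T$, and let $\iota$ be the inclusion of the first summand. The formula
\[
U(x\oplus y)=x-VV^*x+V\theta V^*x+V\iota y
\]
defines a unitary from the space of $H\oplus S$ onto that of $H$. It maps $\mathcal D(H_j\oplus S_j)$ into $\mathcal D(H_j)$. Since $\theta$ and $\iota$ are exact intertwiners,
\[
\Phi_\infty\big(H_jU-U(H_j\oplus S_j)\big)\le5(\kappa+1)\delta .
\]
By self-adjointness, $U$ maps the first domain onto the second. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{The converse of the Kato-Rosenblum theorem}

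Fix a tuple $H$ and write $\zeta_C=\zeta_C(H)$. Put $y_C=\zeta_{\hat C}-\zeta_C$, where $\hat C$ is the dyadic parent of $C$, with $\zeta_{\hat C}=I$ if $C$ has side $1$. The projections $E_H(C)y_C\in\N_H$ are finite and mutually orthogonal. Let $e_0$ be their sum. By (C2), $e_0$ is a sum of projections of finite trace in $\N_H$, so it is orthogonal to $P_\Phi(H)$. Summing over $C$ and its ancestors gives $E_H(C)(I-\zeta_C)\le e_0$. Restricting $H$ to $P_\Phi(H)$, to $e_0$ and to the remainder, we therefore have
\begin{equation}\label{eq:dec}
H=H_a\oplus H_0\oplus S,\qquad P_\Phi(S)=0,\qquad E_S(C)\le\zeta_C\ \text{ for all }C .
\end{equation}

The spectral projections of open sets in the next theorem are the familiar invariants for approximate equivalence in operator norm; see \cite{Sh}.

\begin{theorem}\label{thm:class}
For $n$-tuples $H$ and $H'$ affiliated with $\M$, the following are equivalent.
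\begin{enumerate}
\item[(i)] For every $\epsilon>0$ there are a unitary $U\in\M$ and $K_j\in\K_\Phi$ with $H_j'=UH_jU^*+K_j$ and $\Phi_\infty(K_j)<\epsilon$ for all $j$.
\item[(ii)] There is $W\in\M$ satisfying \eqref{eq:W}, and $E_H(O)\sim E_{H'}(O)$ for every open $O\subseteq\R^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii). The existence of $W$ follows from Lemma \ref{lem:res} and Theorem \ref{thm:KR}, applied to $UHU^*$ and $H'$. For $0\le f\in C_c(\R^n)$, each of $f(H)$ and $f(H')$ is a norm limit of unitary conjugates of the other. Lower semicontinuity of $\tau$ gives $\tau(zf(H))=\tau(zf(H'))$ for all central projections $z$. Now let $f$ increase to $\chi_O$ and apply (C3).

(ii)$\Rightarrow$(i). The projections $\zeta_C$ and $y_C$ are the same for $H$ and $H'$. Decompose $H'=H_a'\oplus H_0'\oplus S'$ as in \eqref{eq:dec}. By assumption, $H_a\approx H_a'$.

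By (C2), each $y_C$ is a countable sum of central projections $y$ with $\tau(yE_H(C^+))<\infty$. For central $z\le y$, the finite measures $\tau(zE_H(\cdot))$ and $\tau(zE_{H'}(\cdot))$ on $C^+$ agree on open sets, so they are equal. By (C3), $yE_H(\Delta)\sim yE_{H'}(\Delta)$ for all Borel $\Delta\subseteq C$. Subdivide $C$ into small cubes and add up the corresponding partial isometries. This shows that the restrictions of $H$ to $yE_H(C)$ and of $H'$ to $yE_{H'}(C)$ are unitarily equivalent up to errors of arbitrarily small norm. On a corner of finite trace, $\Phi_\infty$ is equivalent to the operator norm. Taking direct sums, we get $H_0\approx H_0'$.

Finally, two applications of Proposition \ref{prop:abs} give
\[
H\approx H\oplus S'=H_a\oplus H_0\oplus S\oplus S'\approx H_a'\oplus H_0'\oplus S'\oplus S=H'\oplus S\approx H' .\qedhere
\]
\end{proof}

For bounded tuples, the implication (i)$\Rightarrow$(ii) below can also be deduced from Lemma \ref{lem:unit} and the main theorem of \cite{BSZZ1}.

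\begin{corollary}\label{cor:diag}
For an $n$-tuple $H$ affiliated with $\M$, the following are equivalent.
\begin{enumerate}
\item[(i)] $P_\Phi(H)=0$.
\item[(ii)] For every $\epsilon>0$ there is a diagonal tuple $(H_j+K_j)_j$ with $\Phi_\infty(K_j)<\epsilon$.
\item[(iii)] Some diagonal tuple is a local $\Phi$-perturbation of $H$.
\end{enumerate}
In particular, $H$ is diagonal modulo $\M\cap L^{n,1}$ if and only if $\Pac(H)=0$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:res} gives (ii)$\Rightarrow$(iii). A diagonal tuple is a direct sum of tuples on projections of finite trace, so its $\Phi$-absolutely continuous support is zero. Hence Theorem \ref{thm:KR} gives (iii)$\Rightarrow$(i).

Assume (i), so that $H=H_0\oplus S$ in \eqref{eq:dec}. Let $z_C$ be the central support of $E_S(C)$. Then $z_C\le\zeta_C(H)$, and $z_C$ is the supremum of the $z_{C'}$ over the children $C'$ of $C$. Fix $C$. We can choose recursively central projections $x_D\le z_D$, for dyadic $D\subseteq C$, such that $x_C=z_C$ and each $x_D$ is the sum of the projections attached to the children of $D$. Let $\lambda_D$ be the centre of $D$. The sums $\sum\lambda_Dx_D$ over the cubes $D\subseteq C$ of side $2^{-k}$ converge in norm to a central tuple $G_C$ on $z_C$. The restriction of $G_C$ to $x_D$ has joint spectrum in $\overline D$.

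Put $G=\bigoplus_CG_C$. It is a direct sum of bounded tuples on projections of finite trace, so $P_\Phi(G)=0$. Let $C'$ be any dyadic cube. If the side of $D$ is at most half that of $C'$ and $\overline D$ meets $C'$, then $D^+\subseteq C'^+$, so $x_D\le\zeta_{C'}(H)$. Hence $E_G(C')\le\zeta_{C'}(H)$. Also $E_{G_C}(C^+)=z_C$, which is zero or properly infinite in $\M_\infty$. Hence $E_S(C)\le z_C\le\zeta_C(G)$. Proposition \ref{prop:abs} now applies twice:
\[
H\approx H\oplus G=H_0\oplus S\oplus G\approx H_0\oplus G .
\]
The last tuple is a countable direct sum of bounded tuples on projections of finite trace. Approximating each summand in norm by a diagonal tuple gives (ii). The final assertion follows from Theorem \ref{thm:id}.
\end{proof}

We close by showing that the domain of the wave operators, in \cite{LSSW} and in Theorem \ref{thm:Lor}, cannot be enlarged by even one vector.

\begin{corollary}\label{cor:max}
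Let $H$ be an $n$-tuple and $x\in\mathcal H$. Then $x\in\Pac(H)\mathcal H$ if and only if, for every $n$-tuple $H'=(H_j+K_j)_j$ with $K_j\in\M\cap L^{n,1}$, the vector $e^{itH'}e^{-itH}x$ converges as $|t|\to\infty$ (as $t\to+\infty$, if $n=1$).
\end{corollary}

\begin{proof}
Put $P=\Pac(H)$. The limits exist on $P\mathcal H$ by Proposition \ref{prop:one} and Theorem \ref{thm:Lor}. So we may assume that $Px=0$ and that all the limits exist, and we must show that $x=0$.

Corollary \ref{cor:diag}, applied to $H(I-P)$, gives an admissible tuple $H'=HP\oplus\sum_k\lambda_kq_k$ with $\tau(q_k)<\infty$ and $\sum_kq_k=I-P$. Moving each $\lambda_k$ by a sufficiently small amount, we may assume that $E_H(\{\lambda_k\})x=0$. Let $y$ be the limit for this $H'$. Then $Py=0$ and $q_ky=\lim q_ke^{it(\lambda_k-H)}x$. Averaging over $[0,r]^n$ and letting $r\to\infty$ gives $q_ky=q_kE_H(\{\lambda_k\})x=0$. Therefore $\|x\|=\|y\|=0$.
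\end{proof}

\end{document}
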